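\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\tm}{\tilde\mu}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\hk}{\hat\kappa}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[The critical dimension in the asymptotic Plateau problem]{Hypersurfaces of constant $k$-th mean curvature in hyperbolic space with arbitrary asymptotic boundary: the critical dimension}
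\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymptotic Plateau problem in $\bH^{n+1}$ for constant scalar curvature, and more generally for constant $k$-th mean curvature, is known to be solvable when the boundary at infinity is mean-convex. We decide whether this hypothesis can be removed, for all but five pairs $(k,n)$. If $n\le k+4$, or if $n=k+5$ and $k\ge7$, then every smooth boundary spans a smooth solution for every curvature value in $(0,1)$. If $n\ge k+6$, then for every small curvature value there is a real analytic boundary which spans none. Thus the critical dimension is exactly $k+5$ when $k\ge 7$, and for the scalar curvature only $n=7$ is left open. The main ingredient is an integral estimate for the inscribed radius.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix integers $2\le k\le n$. We use the half-space model of $\bH^{n+1}$, whose ideal boundary is $\bR^n\cup\{\infty\}$. Let $S_k$ be the $k$-th elementary symmetric polynomial, let $H_k=\binom nk^{-1}S_k$, and let $K_k=\{S_1>0,\dots,S_k>0\}$ be the G\r{a}rding cone. We study the following problem of Guan and Spruck \cite{GS}.
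\begin{quote}
Given a bounded domain $\Omega\subset\bR^n$ with smooth boundary $\Gamma$ and a number $\sigma\in(0,1)$, find a smooth complete hypersurface $\Sigma\subset\bH^{n+1}$ such that
\begin{equation}\label{P}
H_k^{1/k}(\kappa[\Sigma])=\sigma,\qquad \kappa[\Sigma]\in K_k,\qquad \partial_\infty\Sigma=\Gamma .
\end{equation}
\end{quote}
By a \emph{solution} we always mean a properly embedded hypersurface $\Sigma=\partial E$, where $E$ is a closed smooth region with ideal boundary $\partial_\infty\bH^{n+1}\setminus\Omega$ and the complement of $E$ has ideal boundary $\overline\Omega$. Curvatures are positive when $E$ is convex. This is the orientation used in \cite{GS,Wang}, where $E$ is the region above a vertical graph over $\Omega$.

The minimal case goes back to Anderson \cite{An}, and constant mean curvature was treated by Tonegawa \cite{To}. In these cases geometric measure theory applies to arbitrary boundaries and gives smooth hypersurfaces for $n\le6$. At the other end, $k=n$, no condition on $\Gamma$ is needed in any dimension \cite{RS,GSX}. For the intermediate values of $k$, Guan and Spruck \cite{GS} solved \eqref{P} when $\Gamma$ is mean-convex and $\sigma>\sigma_0\approx0.37$. The full range $\sigma\in(0,1)$ was reached by Lu \cite{Lu} for $k=n-1$, and by Wang \cite{Wang} for the scalar curvature, $k=2$. Recently Mei and Yan \cite{MY} obtained it for all $k$; see also the independent work \cite{Wang2}.

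All these results for $2\le k<n$ assume that $\Gamma$ is mean-convex. The assumption gives a gradient bound for vertical graphs, on which the curvature estimates rest. In this article we ask whether it can be dropped. The answer depends on the dimension.

\begin{theorem}\label{thm1}
Let $2\le k\le n$, and suppose that
\begin{equation}\label{range}
n\le k+4,\qquad\text{or}\qquad n=k+5\ \text{ and }\ k\ge7 .
\end{equation}
Then \eqref{P} has a solution for every bounded smooth domain $\Omega\subset\bR^n$ and every $\sigma\in(0,1)$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $k\ge2$ and $n\ge k+6$. For every sufficiently small $\sigma>0$ there is a bounded domain $\Omega\subset \bR^n$, with real analytic boundary diffeomorphic to $\bS^{k+3}\times\bS^{n-k-4}$, for which \eqref{P} has no solution.
\end{theorem}

Hence, for $k\ge7$, \emph{the problem is solvable for all $\Gamma$ and all $\sigma$ if and only if $n\le k+5$}. For the scalar curvature, the mean-convexity in the theorem of \cite{Wang} can be removed when $n\le6$ and cannot be removed when $n\ge8$.

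\begin{remark}
We expect the threshold $n\le k+5$ to be correct for every $k$, but we do not prove this. The five pairs $(k,n)=(2,7),(3,8),(4,9),(5,10),(6,11)$ remain open; see Remark \ref{rem:five}. The hypersurface in Theorem \ref{thm1} is not claimed to be a graph or to be connected.
\end{remark}

We describe the proof of Theorem \ref{thm1}. The topology of $\Sigma$ is not known in advance, so we obtain $\Sigma$ as a limit of level sets of steep graphs in $\bH^{n+1}\times\bR$. This is in the spirit of elliptic regularization \cite{Il} and of Eichmair's use of Jang's equation \cite{Ei}; the operator is of the type studied in \cite{GZ}. No useful gradient bound survives in the limit, and three steps take its place.

First, we prove an integral estimate of Schoen--Simon--Yau type \cite{SSY} for the curvature of the largest inscribed ball. Its differential inequality comes from the two-point method of Andrews, Langford and McCoy \cite{ALM}, with the extra gradient term found by Brendle \cite{Br}; see also \cite{BH}. Second, Morse theory turns the integral estimate into the statement that the limit is almost convex at small scales. It then almost splits off $n-k+1$ lines. Third, this splitting yields a bounded supersolution of the linearized equation, even where the limit is thin. The supersolution replaces the vertical component of the normal in a maximum principle like those of \cite{SUW,Wang,MY}.

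Theorem \ref{thm2} comes from a cone with $S_k=0$ over a product of spheres, an analogue of the minimizing cones of \cite{BDG,La}. For $k=2$, the stability of such cones was studied in \cite{BdC,SN}. We construct barriers on both sides of the cone, modelled on the foliations of \cite{BDG,HS}, which force every solution to be singular at the vertex.

Section \ref{s:pre} fixes the notation. Section \ref{s:ineq} treats the inscribed radius and Section \ref{s:app} the approximating problem. The three steps above occupy Sections \ref{s:int}, \ref{s:conv} and \ref{s:curv}. Section \ref{s:ex}, which is independent of Sections \ref{s:ineq}--\ref{s:curv}, proves Theorem \ref{thm2}.

\section{Preliminaries}\label{s:pre}
Put $m=n-k$, $N=n+1$ and $c_0=\binom nk\sigma^k$. For $\kappa\in K_k\subset\bR^N$ with $\kappa_1\ge\dots\ge\kappa_N$, let $\kappa^-=\max\{0,-\kappa_N\}$, and let $(\kappa|i)$ be $\kappa$ with its $i$-th entry deleted. We use these standard facts \cite{LT,XJW}: $(\kappa|i)\in K_{k-1}$, $\kappa_k>0$, and
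\begin{equation}\label{std}
\begin{gathered}
\kappa^-\le\tfrac{N-k}{k}\kappa_1,\qquad \kappa^-\le (N-k)\kappa_k,\qquad
c\,\kappa_1\cdots\kappa_{k-1}\le S_{k-1}\le C\kappa_1\cdots\kappa_{k-1},\\
S_{k-1}(\kappa|i)\ge cS_{k-1}\quad\text{for } i\ge k .
\end{gathered}
\end{equation}
Also, $S_k/S_{k-1}$ is increasing and concave on $K_{k-1}$. Hence so is
\[
f=\frac{S_k-c_0}{S_{k-1}} .
\]
Note that $f(\kappa',0)=0$ means $H_k(\kappa')=\sigma^k$ for $\kappa'\in\bR^n$. We write $F^{ij}$ for the derivative of $f$ as a function of symmetric matrices, and
\[
\cF=\sum F^{ii},\qquad \cS=\sum F^{ii}\kappa_i,\qquad Q=\sum F^{ii}\kappa_i^2,\qquad \|X\|^2=F^{ij}X_iX_j .
\]

\begin{lemma}\label{alg}
Let $\kappa\in K_k$ and $0<\lambda=f(\kappa)\le\lambda_0$. Then, with constants depending on $n,k,\sigma,\lambda_0$:
\begin{enumerate}
\item $\cF\le N$ and $kF^{ii}\ge (S_{k-1}(\kappa|i)/S_{k-1})^2$. In particular $F^{ii}\ge c$ for $i\ge k$.
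\item $\lambda\le\cS\le C$ and $c\lambda\le\kappa_k\le C(1+\kappa^-)$.
\item $Q\le(1-\frac1k)\kappa_1\cS+C(1+\kappa^-)^2$.
\item Every subspace of $\bR^N$ of dimension $m+2$ contains a unit vector $v$ with $\sum F^{ii}\kappa_i^2v_i^2\ge c(\kappa^-)^2$.
\end{enumerate}
The constants in (1) and the lower bound for $\kappa_k$ depend only on $n,k$.
\end{lemma}

\begin{proof}
Fix $i$ and put $e_j=S_j(\kappa|i)$. We have $S_{k-1}F^{ii}=e_{k-1}-\lambda e_{k-2}$, so $\cF\le N$. Since $\lambda\le S_k/S_{k-1}$, also $S_{k-1}^2F^{ii}\ge e_{k-1}^2-e_ke_{k-2}$. Let $g=S_{k-1}/S_{k-2}$, evaluated at $(\kappa|i)$. The identity $\sum_j \kappa_j^2\,\partial_jS_l=S_1S_l-(l+1)S_{l+1}$ gives
\[
k(e_{k-1}^2-e_ke_{k-2})=e_{k-1}^2+e_{k-2}^2\sum_{j\ne i}g_j\kappa_j^2 .
\]
This proves (1). As $g$ is symmetric, concave and homogeneous of degree one, its derivative with respect to the smallest entry is at least $c$. For $i<k$ we use $S_{k-1}=e_{k-1}+\kappa_ie_{k-2}$ and \eqref{std} to get
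\[
F^{ii}\kappa_i^2\ge c\,\kappa_i^2\,\frac{e_{k-1}^2+e_{k-2}^2(\kappa^-)^2}{e_{k-1}^2+e_{k-2}^2\kappa_i^2}\ge c\min\{\kappa_i,\kappa^-\}^2\ge c(\kappa^-)^2 .
\]
The same bound holds for $i=N$ by (1). The axes $1,\dots,k-1,N$ span a space of dimension $k$, and $k+m+2>N$. This proves (4).

Next, $\cS=\lambda+kc_0/S_{k-1}$, and $S_{k-1}\ge c$ by Maclaurin's inequality, since $S_k>c_0$. Expanding $S_k$ gives $c\kappa_k-C\kappa^-\le S_k/S_{k-1}\le C\kappa_k$, and $S_k/S_{k-1}=\lambda+c_0/S_{k-1}$. This proves (2). Finally,
\[
S_{k-1}Q=c_0S_1+k\lambda S_k-(k+1)S_{k+1}.
\]
Here $S_1\le(k-1)\kappa_1+C\kappa_k$ and $|S_{k+1}|\le CS_{k-1}\kappa_k^2$, which gives (3).
\end{proof}

Now consider $\bH^{n+1}\times\bR$ with the product metric and coordinates $(x,s)$. For $0<\e<1$ and a positive function $u$ on $\bH^{n+1}$, let $G$ be the graph $s=u(x)/\e$. Let $\nu$ be its downward unit normal and $A=\nabla\nu$, and put
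\[
\omega=-\langle\nu,\partial_s\rangle=(1+\e^{-2}|\nabla u|^2)^{-1/2},\qquad \tau=\partial_s+\omega\nu,\qquad B=A+\omega I .
\]
Given a smooth function $b\ge1$ on $\bH^{n+1}$, the approximating equation is
\begin{equation}\label{eq}
f(B)=\lambda:=b\,u,\qquad B\in K_k .
\end{equation}
Until Section \ref{s:ex}, $\kappa_i$ are the eigenvalues of $B$, and we regard $\lambda=\e s\,b(x)$ as an ambient function. We have $\nabla\omega=-A\tau$ and $\nabla\tau=\omega A$, and the Codazzi equation reads
\begin{equation}\label{cod}
\nabla_lA_{ij}-\nabla_jA_{il}=\delta_{ij}\beta_l-\delta_{il}\beta_j,\qquad |\beta|\le\omega .
\end{equation}
Define $Lv=F^{ij}\nabla_{ij}v-\cF\,\langle\tau,\nabla v\rangle$. Differentiating \eqref{eq} gives $F^{ij}\nabla_lA_{ij}=\lambda_l+\cF(A\tau)_l$. Therefore, for an ambient function $\xi$ and an ambient vector field $V$,
\begin{align}
L\xi&=F^{ij}\overline\nabla_{ij}\xi-\cS\,\nu(\xi)-\cF\,\partial_s\xi,\label{Lxi}\\
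L\omega&=-\e b-\omega\big(\nu(\lambda)+F^{ij}(A^2)_{ij}+O(1)\big),\label{Lom}\\
L\langle\nu,V\rangle&=-Q\langle\nu,V\rangle+O(1+\sqrt Q),\qquad \nabla\langle\nu,V\rangle=BV^\top+O(1).\label{LV}
\end{align}
The error in \eqref{Lom} depends only on $n$. Those in \eqref{LV} depend on bounds for $V$, $\lambda$ and their derivatives.

\section{The inscribed radius}\label{s:ineq}
Assume \eqref{range} from now until Section \ref{s:ex}. Then we can fix numbers $q$ and $\delta_0$ with
\begin{equation}\label{q}
q>1,\qquad 2q>m-1,\qquad (q-1)^2<\delta_0<\min\{2k/N,\,7/4\}.
\end{equation}
This is the only use of \eqref{range}. In this section $u$ solves \eqref{eq}, and we work over a compact subset of $\bH^{n+1}$. Constants depend on that set and on a $C^2$ bound for $\lambda$ near the points considered. As $F^{ij}(A^2)_{ij}=Q+O(1)$, \eqref{Lom} gives
\begin{equation}\label{super}
L\omega\le(-Q+C)\,\omega .
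\end{equation}

Put $\varrho=x_{n+1}$. The map $(x,s)\mapsto(x_1,\dots,x_n,\varrho\cos s,\varrho\sin s)$ shows that $\varrho^2$ times the product metric is flat. Let $\bn$, $h_{ij}$ and $\tk_i$ be the normal, the second fundamental form and the principal curvatures of $G$ in the flat metric. With $\varphi=-\log\varrho-s$ and $\varphi_\bn=\langle D\varphi,\bn\rangle$, we have $B=\varrho\,(h+\varphi_\bn I)$. Fix $r_*>0$ so small that flat balls of radius $4r_*$ are embedded, and set
\[
\tm(\bx)=\max\Big\{\frac1{r_*},\ \sup_{\by\in G,\ 0<|\bx-\by|\le3r_*}\frac{2\langle\bx-\by,\bn(\bx)\rangle}{|\bx-\by|^2}\Big\},\qquad \mu=\varrho\tm .
\]
The flat ball of radius $1/\tm$ tangent to $G$ at $\bx$ from above lies in the epigraph of $u/\e$, and $\kappa_1\le\mu+C$. In polar coordinates for $\by$ about $\bx$, the quotient extends smoothly to $\by=\bx$. So $\tm$ is locally the maximum of a compact family of smooth functions, and it is locally Lipschitz and semiconvex.

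Let $\delta=7/4$ at points where $\kappa^-\le\mu/8$, and $\delta=\delta_0$ elsewhere. By Lemma \ref{alg}(1),
\begin{equation}\label{dich}
\delta=7/4\qquad\text{or}\qquad Q\ge c\mu^2 .
\end{equation}

\begin{lemma}\label{two}
Where $\mu\ge C$, we have, with $X=\nabla\log\tm$,
\[
L\log\tm\ge\mu\cS-Q+(\delta-1)\|X\|^2-C(1+\|X\|).
\]
This holds for every smooth function touching $\tm$ from above, and hence almost everywhere.
\end{lemma}

\begin{proof}
Let $\Phi$ touch $\tm$ from above at $\bx$. In this proof derivatives are taken in the flat metric, in a frame diagonalizing $h$ at $\bx$. We show that
\begin{equation}\label{flat}
F^{ii}\Phi_{ii}+\cF\varphi_i\Phi_i\ge\frac{\cS}{\varrho}\Phi^2-\Phi F^{ii}\tk_i^2+\sum_{\tk_i<\Phi}\frac{2F^{ii}\Phi_i^2}{\Phi-\tk_i}-C\Phi,
\end{equation}
and that $\Phi_i=0$ if $\tk_i=\Phi$. This suffices. Indeed, $L\Phi$ is $\varrho^2$ times the left side, up to $O(\|\nabla\Phi\|)$. Moreover $\varrho^2F^{ii}\tk_i^2=Q+O(1)$, and by \eqref{std} and \eqref{q}, for large $\mu$,
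\[
\frac{2\Phi}{\Phi-\tk_i}\ge\frac{2\mu}{\mu+\kappa^-+C}\ge\delta .
\]

Freeze $F^{ij},\cF,\cS$ at $\bx$. Define the ambient function $a=(\cS+\lambda-\lambda(\bx))/\varrho$, and let $\Psi=a-\cF\varphi_\bn$ on $G$. By concavity of $f$, we have $F^{ij}h_{ij}(\by)\ge\Psi(\by)$ in any orthonormal frame at any nearby $\by\in G$, with equality at $\bx$. In particular $F^{ii}h_{iil}=\Psi_l$ at $\bx$.

\emph{Case 1: the supremum is attained at some $\by\ne\bx$.} We follow \cite{Br}. Put $W=\bx-\by$ and $d=|W|$. The function $Z=\frac12\Phi(\bx)|\bx-\by|^2-\langle\bx-\by,\bn(\bx)\rangle$ has a local minimum $0$ at this pair. The first order conditions are
\[
\bn(\by)=\bn(\bx)-\Phi W,\qquad \tfrac12d^2\Phi_i=-(\Phi-\tk_i)W_i .
\]
At $\by$ use the frame obtained by reflection in $W^\perp$. Since $\langle W,\bn(\bx)\rangle=\frac12\Phi d^2$, we get
\begin{gather*}
Z_{x_ix_i}=\tfrac12d^2(\Phi_{ii}-\Phi^2\tk_i+\Phi\tk_i^2)+2\Phi_iW_i+\Phi-\tk_i-h_{iil}W_l,\\
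Z_{x_iy_i}=-(\Phi-\tk_i),\qquad Z_{y_iy_i}=\Phi-h_{ii}(\by).
\end{gather*}
From $F^{ii}(Z_{x_ix_i}+2Z_{x_iy_i}+Z_{y_iy_i})\ge0$ it follows that
\[
F^{ii}\Phi_{ii}\ge F^{ii}(\Phi^2\tk_i-\Phi\tk_i^2)+\sum_{\tk_i<\Phi}\frac{2F^{ii}\Phi_i^2}{\Phi-\tk_i}+\frac2{d^2}\big(\Psi(\by)-\Psi(\bx)+\Psi_lW_l\big).
\]
The contribution of $a$ to the last term is $O(\Phi)$. The first order conditions give
\[
\varphi_\bn(\by)-\varphi_\bn(\bx)+(\varphi_\bn)_lW_l=\tfrac12d^2\big(\varphi_l\Phi_l-\Phi^2\varphi_\bn+O(\Phi)\big).
\]
As $F^{ii}(\tk_i+\varphi_\bn)=\cS/\varrho$, we obtain \eqref{flat}.

\emph{Case 2: $\Phi=\tk_1=\dots=\tk_r>\tk_{r+1}$.} Then $\Phi$ touches $\tk_1$ from above. By \cite[Lemma 5]{BCD}, $h_{ppi}=\Phi_i$ for $p\le r$, and
\[
\Phi_{ii}\ge h_{11ii}+2\sum_{p>r}\frac{h_{1pi}^2}{\Phi-\tk_p}.
\]
The osculating ball is inscribed, so $h_{ppp}=0$, that is $\Phi_p=0$, for $p\le r$. Differentiating \eqref{eq} twice and using concavity gives
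\[
F^{ii}h_{ii11}\ge\Psi_{11}+2\sum_{p>r}\frac{F^{pp}-F^{11}}{\Phi-\tk_p}\Phi_p^2,\qquad
\Psi_{11}=-\cF(\varphi_l\Phi_l-\Phi^2\varphi_\bn)+O(\Phi).
\]
Together with $h_{11ii}=h_{ii11}+\Phi^2\tk_i-\Phi\tk_i^2$ and $h_{1p1}=\Phi_p$, this proves \eqref{flat}.
\end{proof}

Let $\xi:G\to[0,1]$ be Lipschitz, compactly supported, and $C^2$ where positive. We call $\xi$ a \emph{$(\theta,\Lambda)$-cutoff} if there are $\beta\ge k+2$ and $M$ such that $\chi=\beta\log\xi$ satisfies
\begin{equation}\label{cut}
L\chi\ge\Lambda-\theta\|\nabla\chi\|^2-\theta\mu\cS,\qquad \|\nabla\chi\|\le\theta\mu\qquad\text{wherever }\tm\xi^2\ge M .
\end{equation}
We always take $M$ so large that Lemma \ref{two} applies there. Fix $\theta_0\in(0,\frac12)$ such that $l=1+2\theta_0$ satisfies $l(1-\frac1k)<1$ and $l(1-\delta_0)<1$.

\begin{lemma}\label{mp}
Let $\psi\ge c_1>0$ be continuous on the support of $\xi$. Suppose that at each point where $\xi>0$, $\psi$ is touched from above by a smooth function satisfying, at that point,
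\begin{equation}\label{psi}
L\psi\le\big[-(1-\theta_0)Q+(1-\tfrac1k)\mu\cS+C_1\big]\psi .
\end{equation}
If $\xi$ is a $(\theta,\Lambda)$-cutoff, with $\theta$ small depending on $n,k$, and $\Lambda$ large depending on $C_1$ and the constant in Lemma \ref{two}, then $\tm\,\xi^\beta\le M(\psi/c_1)^l$.
\end{lemma}

\begin{proof}
It suffices to show that $\tm\xi^2<M$ at a maximum point of $\log\tm+\chi-l\log\psi$. Suppose not, and put $Y=\nabla\chi$. There $l\nabla\log\psi=X+Y$. Since $l(1-\theta_0)>1$, Lemma \ref{two}, \eqref{cut} and \eqref{psi} give
\[
0\ge c(\mu\cS+Q)+\Lambda-C+(\delta-1)\|X\|^2+l^{-1}\|X+Y\|^2-C\|X\|-\theta\|Y\|^2 .
\]
If $\delta=7/4$, the quadratic terms are at least $c(\|X\|^2+\|Y\|^2)$. Otherwise they are at least $c\|X\|^2-C(n,k)\|Y\|^2$, and $\|Y\|^2\le C(n,k)\theta^2Q$ by \eqref{cut} and \eqref{dich}. In both cases we get $0\ge\Lambda-C$, a contradiction.
\end{proof}

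\section{The approximating problem}\label{s:app}
For a round ball $U$ in $\partial_\infty\bH^{n+1}$, let $d_U$ be the signed distance to the hyperplane spanning $\partial U$, positive on the side of $U$. Let $K$ be the closure of the union of the half-spaces $\{d_U>0\}$ with $U\cap\Omega=\emptyset$. Fix $d_0,d_1>0$ with $\tanh4d_0<\sigma<\tanh d_1$. Choose $\vartheta:\bH^{n+1}\to[0,1]$, with bounded derivatives of all orders, equal to $1$ within distance $d_0$ of $K$ and to $0$ beyond distance $2d_0$. We take $b=e^{j\vartheta}$.

In this section we use the generalized maximum principle \cite{CY}. For brevity we argue as if extrema were attained.

\begin{proposition}\label{exist}
For all $j\ge0$ and $0<\e<1$, equation \eqref{eq} has a smooth positive solution on $\bH^{n+1}$ with bounded derivatives of all orders. It satisfies $u\le f(\mathbf 1)$ and $\omega\ge\e/C$, where $C$ depends only on $n$ and $\sup u|\nabla\log b|$.
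\end{proposition}

\begin{proof}
We use the continuity method in $j$, in the space of functions whose $C^{4,1/2}$ norms on unit balls are uniformly bounded. For $j=0$ take $u=f(\mathbf1)>0$. The linearized operator has zeroth order coefficient $-b\le-1$, so it is invertible.

At a maximum of $u$ we have $B\le I$, and at a minimum $B\ge I$. Hence $e^{-j}f(\mathbf1)\le u\le f(\mathbf1)$. At a minimum of $\omega$, \eqref{Lom} gives $\e b\le\omega\,b\,(C+u|\nabla\log b|)$, which is the gradient bound. Since $\cS\ge\lambda\ge e^{-j}f(\mathbf1)$, any fixed smooth cutoff on $\bH^{n+1}$ satisfies \eqref{cut} when $M$ is large. Any point can be moved to a fixed one by an isometry. So Lemma \ref{mp}, with $\psi=\omega$, bounds $\kappa_1$ on $G$ in terms of $j$ and $\e$. Then $B$ stays in a compact subset of $K_k$, and the Evans--Krylov and Schauder estimates complete the proof.
\end{proof}

\begin{lemma}\label{bar}
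There is $t_1>0$ such that, for $j$ large and $\e$ small depending on $j$,
\[
u\le Ce^{-j}\ \text{ where }\dist(\cdot,K)<3d_0,\qquad u>t_1\ \text{ where } d_U\ge d_1+1\text{ for some }U\subset\Omega .
\]
\end{lemma}

\begin{proof}
Let $d=\pm d_U$ and $\Phi'\ge0$. For the function $\Phi(d)$, the tensor $B$ has the eigenvalue $\sqrt{1-\omega^2}\tanh d+\omega$ with multiplicity $n$, and the eigenvalue $\omega+\Phi''\omega^3/\e$.

Let $U\cap\Omega=\emptyset$, $d=-d_U$ and $\gamma=C_0e^{-j}$. Take $\Phi$ smooth, with $\Phi=\gamma$ on $(-\infty,0]$, $\Phi'>0$ on $(0,\infty)$, $\Phi(3d_0)\le2\gamma$ and $\Phi(4d_0)\ge f(\mathbf1)$. Suppose $u-\Phi(d)$ has a positive maximum; there $d\le 4d_0$. If $d\le d_0$, then $b=e^j$ and $\kappa_k\le\kappa_2\le2$. So $e^ju\le C$ by Lemma \ref{alg}(2), which is false for large $C_0$. If $d_0\le d\le4d_0$, then $B\le(\tanh4d_0,\dots,\tanh4d_0,0)+o(1)$ as $\e\to0$. This contradicts $S_k(B)>c_0$.

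Let $U\subset\Omega$, $d=d_U$ and $2t_1=f(\tanh d_1,\dots,\tanh d_1,0)>0$. Take $\Phi=2t_1(1-e^{d_1-d})$, so that $\Phi''\omega^3/\e=-\omega^2\sqrt{1-\omega^2}$. At a positive maximum of $\Phi(d)-u$ we have $d\ge d_1$ and $b=1$. Then $u=f(B)\ge2t_1>\Phi$, a contradiction.
\end{proof}

Choose such $\e=\e_j\to0$ for $j=1,2,\dots$, and call the solutions $u_j$. By Lemma \ref{bar}, $u_j|\nabla\log b|$ is bounded. Hence
\[
\phi:=\omega/\e\ge c,\qquad |\nabla u_j|\le C .
\]
Along a subsequence, $u_j$ converges locally uniformly to a Lipschitz function, from now on denoted $u$. Put
\[
E_t=\{u\le t\},\qquad \cT=\{\dist(\cdot,K)\ge3d_0\}\cap\bigcap_{U\subset\Omega}\{d_U\le d_1+1\}.
\]
The solution will be $\partial E_0$. The set $\cT$ is bounded in $\bR^{n+1}$, and $\partial_\infty\cT\subset\Gamma$. For $0\le t<t_1$ we have $\partial E_t\subset\cT$.

For $0<t<t_1$ and large $j$, the \emph{window} $\{|u_j-t|\le\sqrt\e\}\subset G$ lies over $\cT$. There $b=1$ and $\cS\ge\lambda\ge t/2\ge\sqrt\e$. From now on, all statements hold for $j$ large depending on $t$, locally uniformly in $t$. \emph{Constants do not depend on $j$ or $t$}, except those written $C_t$.

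\begin{lemma}\label{weight}
For every compact $\cK\subset\cT$ there is a compact $\cK'\subset\cT$ with the following property. For all $\theta,\Lambda>0$ there is a $(\theta,\Lambda)$-cutoff $\xi$, supported in the part of the window over $\cK'$, such that $|\nabla\xi|+|L\xi|\le C$ where $\xi>0$, and $\xi\ge c$ over $\cK\cap\{|u_j-t|\le\sqrt\e/2\}$.
\end{lemma}

\begin{proof}
Let $(x',\varrho)\in\cT$ with $\varrho$ small, and let $d$ be the signed distance from $x'$ to $\Gamma$, positive in $\Omega$. Let $r$ be a uniform radius of interior and exterior tangent balls of $\Omega$. The exterior ball and $\dist(\cdot,K)\ge3d_0$ give $(r+d)^2+\varrho^2-r^2\ge2r\varrho\sinh3d_0$. So $d\ge c\varrho$, and then $(r-d)^2+\varrho^2<r^2$. Hence the point lies in a half-space $\{d_U>0\}$ with $\overline U\subset\Omega$. The closure of such a half-space meets $\cT$ in a compact set.

Take $y>0$ small, with $\cK\subset\{\varrho\ge y\}$, and cover $\cT\cap\{y/2\le\varrho\le y\}$ by finitely many such half-spaces $\{d_{U_i}>0\}$. Let $\pi(\varrho)\ge0$ be smooth, equal to $0$ for $\varrho\le y/2$ and to $1$ for $\varrho\ge y$. Let $\rho$ be the distance from a fixed point. For $\Lambda_0\ge3$ put
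\[
\zeta=\sum_i(\sinh d_{U_i})_+^{\Lambda_0}+\gamma\,\pi(\varrho)e^{\Lambda_0\cosh\rho}.
\]
The functions $\sinh d_U$ and $\cosh\rho$ satisfy $\nabla^2v=vg$. So, for small $\gamma>0$, we have $\nabla^2\zeta\ge\frac12\Lambda_0\zeta g$ on $\cT$. The support $\cK'$ of $\zeta|_\cT$ is compact and independent of $\Lambda_0$. Normalize so that $\zeta\le1$ on $\cT$.

Let $\eta=1-(\e s-t)^2/\e$ and $\xi=\zeta\eta_+$. At least two eigenvalues of $F^{ij}$ are bounded below, so \eqref{Lxi} gives $L\zeta\ge c\Lambda_0\zeta-C\cS$. Also $|\nabla\eta|+|L\eta|\le C\sqrt\e\le C\cS$. Therefore
\[
L\chi\ge c\beta\Lambda_0-\tfrac2\beta\|\nabla\chi\|^2-C\beta\cS\xi^{-2},\qquad \|\nabla\chi\|\le C\beta\xi^{-1}.
\]
Choose $\beta$ and $\Lambda_0$ large, and then $M$ large.
\end{proof}

By \eqref{super}, Lemma \ref{mp} applies with $\psi=\phi$. It gives
\begin{equation}\label{first}
\tm\le C\phi^{\,l}\qquad\text{on the part of the window over any compact set.}
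\end{equation}

\section{The integral estimate}\label{s:int}
We first check that $L$ is close to divergence form.

\begin{lemma}\label{div}
On the window, $\dv(S_{k-1}F\nabla v)=S_{k-1}\big[Lv+O\big((1+\omega/t)\|\nabla v\|\big)\big]$.
\end{lemma}

\begin{proof}
Let $T_r=\partial S_{r+1}/\partial B$, with $T_{-1}=0$. Then $S_{k-1}F=T_{k-1}-\lambda T_{k-2}$. The tensor $B$ satisfies \eqref{cod} with $\beta$ replaced by $\beta'=\beta+\nabla\omega=-B\tau+O(\omega)$. Since $T_{r-1}B=S_rI-T_r$,
\[
\dv T_r=(N-r)T_{r-1}\beta'=-(\tr T_r)\tau+(N-r)T_r\tau+T_{r-1}O(\omega).
\]
The terms with $\tr T_r$ produce the drift in $L$. Monotonicity of the quotients $S_r/S_{r-1}$ gives $0\le\lambda^2T_{k-3}\le\lambda T_{k-2}\le T_{k-1}$, and $|\nabla\lambda|\le\e\le\lambda$. So all other terms are bounded by $C(1+\omega/t)\sum_iS_{k-1}(\kappa|i)|v_i|$. Now use Lemma \ref{alg}(1).
\end{proof}

\begin{proposition}\label{ssy}
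Let $G'$ be the part of $G$ over $\cK\cap\{|u_j-t|\le\sqrt\e/2\}$, where $\cK\subset \cT$ is compact. Then
\[
\int_{G'}S_{k-1}\,(1+\kappa^-)^2\mu^{2q}\le C\e^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $G''$ be the part of the window over $\cK'$. Then
\begin{equation}\label{area}
\int_{G''}\omega\le C,\qquad |G''|\le C\e^{-1/2}.
\end{equation}
The first integral is a volume in $\cK'$. For the second, multiply
\[
\dv\frac{\nabla u_j}{\sqrt{\e^2+|\nabla u_j|^2}}=\tr A\ge-N
\]
by a fixed cutoff times $\min\{(u_j-t+\sqrt\e)_+,2\sqrt\e\}$, and integrate by parts.

By \eqref{q} there is $a\in(0,1)$ with $a(\delta_0-1+2q)>q^2$. Put $\gamma=a+3a/(4q)$. Take $\xi$ from Lemma \ref{weight}, and define
\[
v=\log\max\{\tm,M\xi^{-2}\},\qquad \mathcal V=e^{2q(v+\chi)}S_{k-1}F\,\nabla(av+\gamma\chi-\log\omega).
\]
Write the almost everywhere divergence of $\mathcal V$ as $e^{2q(v+\chi)}S_{k-1}\mathcal D$. The function $v$ is locally semiconvex, and $\mathcal V$ vanishes at the boundary of $\{\xi>0\}$. Hence
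\begin{equation}\label{neg}
\int e^{2q(v+\chi)}S_{k-1}\mathcal D\le0 .
\end{equation}

Put $X=\nabla v$, $Y=\nabla\chi$, $Z=\nabla\log\omega$ and $J=X+Y$. On $\{\tm\xi^2>M\}$, Lemmas \ref{two} and \ref{div}, \eqref{super} and \eqref{cut} give
\begin{multline*}
\mathcal D\ge(a-\gamma\theta)\mu\cS+(1-a)Q+\gamma\Lambda+\mathcal Q-\gamma\theta\|Y\|^2\\
-C-C(1+\omega/t)(\|X\|+\|Y\|+\|Z\|),
\end{multline*}
where $C$ is independent of $\Lambda$, and
\begin{align*}
\mathcal Q&=a(\delta-1)\|X\|^2+\|Z\|^2+2qF^{ij}J_i(aX+\gamma Y-Z)_j\\
&=\|Z-qJ\|^2+[a(\delta-1+2q)-q^2]\|J\|^2+2a(\tfrac74-\delta)F^{ij}J_iY_j+a(\delta-1)\|Y\|^2 .
\end{align*}
If $\delta=7/4$, then $\mathcal Q\ge c(\|X\|^2+\|Y\|^2+\|Z\|^2)$. Otherwise the same bound holds up to a term $C(n,k)\|Y\|^2\le C(n,k)\theta^2Q$. So for small $\theta$ and large $\Lambda$,
\[
\mathcal D\ge c(1+Q+t\mu)-C\omega^2/t^2 .
\]
Thus $\mathcal D\ge c(1+Q)$ unless $\mu\le C_t$. Where $\mu\le C_t$, the error contributes at most $C_t\int\omega\le C_t$ to \eqref{neg}.

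Almost everywhere on $\{\tm\xi^2\le M\}$, the derivatives of $v$ are those of $-2\log\xi$. There \eqref{super} gives $\mathcal D\ge-C\xi^{-2}(1+\omega^2/t^2)$. Also $S_{k-1}\le C\xi^{-2(k-1)}$ and $e^{2q(v+\chi)}\le C\xi^{2k}$. By \eqref{area}, this set contributes at least $-C\e^{-1/2}-C_t$.

We conclude that $\int_{G'}S_{k-1}(1+Q)\mu^{2q}\le C\e^{-1/2}+C_t$. Since $Q\ge c(\kappa^-)^2$, the proposition follows for large $j$.
\end{proof}

\begin{remark}\label{rem:five}
The exponent $2q+2$ has to exceed $m+1$, the scaling dimension of $\int S_{k-1}$. For $m=5$ this needs $\delta_0>1$, that is $2k>n+1$, or $k\ge7$. This is why five pairs are missing from our results.
\end{remark}

\section{Almost convexity}\label{s:conv}
In this section and the next, balls and distances in $\bH^{n+1}\subset\bR^{n+1}$ are Euclidean. We fix a compact set $\cK\subset\bH^{n+1}$, and put $\alpha=\min\{1,2q+1-m\}>0$.

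\begin{lemma}\label{slice}
Let $0<t<t_1$. For large $j$ there is a set $D=\{u_j\le t+o(1)\}$, where the $o(1)$ is an affine function, which has smooth boundary near $\cK$ and the following property. Its Euclidean principal curvatures $\hk_1\ge\dots\ge\hk_n$ satisfy
\begin{equation}\label{sl}
\int_{\partial D\cap\cK\cap\{\hk_n\le-C_2\}}|\hk_n|^\alpha\prod_{i=1}^n(|\hk_i|+|\hk_n|)\le C .
\end{equation}
\end{lemma}

\begin{proof}
Put $w=u_j/\e$. Consider $D=\{w\le z+\ell\cdot x\}$, with $\ell\in\bR^{n+1}$, $|\ell|\le1$ and $|z-t/\e|\le\frac14\e^{-1/2}$. Over $\cK$, the set $\partial D$ lifts into $G'$. Let $\upsilon=|Dw-\ell|/\sqrt{1+|Dw|^2}$. The second fundamental form of $\partial D$ is, up to a bounded positive factor, $\upsilon^{-1}$ times the restriction of $B+O(1)$ to a hyperplane. By the min-max principle and Lemma \ref{alg}(2),
\[
|\hk_i|\le C\upsilon^{-1}(\kappa_i+1+\kappa^-)\ \ (i<k),\qquad |\hk_i|\le C\upsilon^{-1}(1+\kappa^-)\ \ (i\ge k).
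\]
So the integrand in \eqref{sl} is at most $C\upsilon^{-n-\alpha}\Pi$, where
\[
\Pi=(1+\kappa^-)^{m+1+\alpha}\prod_{i<k}(\kappa_i+1+\kappa^-).
\]
If $\kappa^-\ge1$, then $\Pi\le CS_{k-1}(1+\kappa^-)^2\mu^{2q}$ by \eqref{std}. If $\kappa^-<1$, then $\Pi\le C_tS_{k-1}$, because $\kappa_k\ge ct$. In this second case, $\hk_n\le-C_2$ with $C_2$ large forces $\upsilon\le1/4$, and hence $\omega\ge c$. For any $M$, Proposition \ref{ssy} and \eqref{area} give
\[
\int_{G'\cap\{\omega\ge c\}}S_{k-1}\le CM^{-2q}\e^{-1/2}+CM^{k-1}.
\]
So this integral is $o(\e^{-1/2})$. Thus the integral of $\Pi$ over the relevant points is at most $C\e^{-1/2}$.

Now integrate \eqref{sl} in $z$ and $\ell$. The coarea formula supplies a factor $\upsilon$, and $\int\upsilon^{1-n-\alpha}\,d\ell\le C$, since $n-1+\alpha<n+1$. So the average of \eqref{sl} is bounded. By Sard's theorem we can choose $(z,\ell)$ as required.
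\end{proof}

\begin{proposition}\label{conv}
There are $r_0,\alpha',C>0$ with the following property. Let $0\le t<t_1$ and $x\in E_t\cap\cK$, and let $\cC$ be the component of $E_t\cap\overline B_{r_0}(x)$ containing $x$.
\begin{enumerate}
\item For $y\in\cC$ and $d=|x-y|$, there is $y'$ with $|y'-\frac{x+y}2|\le Cd^{1+\alpha'}$ which lies in the same component of $E_t\cap\overline B_{2d}(x)$ as $x$.
\item If $x\in\partial E_t$, there is a unit vector $\nu_x$ with $\langle y-x,\nu_x\rangle\le C|y-x|^{1+\alpha'}$ for all $y\in\cC$.
\end{enumerate}
In particular, any ball in $E_t$ which touches $\partial E_t$ at $x$ has outer normal $\nu_x$ there.
\end{proposition}

\begin{proof}
We first prove (1) and (2) for a set $D$ given by Lemma \ref{slice} on a larger compact set, with $\nu_x$ its outer normal. We may assume that $d$ is small.

A \emph{foot} of a point $z$ is a pair $(p,r)\in\partial D\times(0,\infty)$ with $z=p+r\nu_p$. Call it \emph{bad} if $1+r\hk_n(p)\le0$. Let $n_R(z)$ be the number of bad feet with $r\le R$. The area formula and \eqref{sl} give, for small $R$,
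\begin{equation}\label{nR}
\int n_R(z)\,dz\le\int_{\{\hk_n\le-1/R\}}\int_0^R\prod_i|1+r\hk_i|\,dr\le CR^{n+1+\alpha},
\end{equation}
where $z$ ranges over a neighborhood of $\cK$.

For almost every $z$, apply Morse theory to $|\cdot-z|^2$ on $D$. As $r$ grows, a new component of $D\cap\overline B_r(z)$ is born at each foot which is not bad, and at $z$ if $z\in D$. Components merge only at bad feet, two at a time. So each component of $D\cap B_R(z)$ contains at most $1+n_R(z)$ births, and if $n_R(z)=0$ nothing merges.

\emph{Step 1: if $x,y$ are connected in $D\cap\overline B_{r_0}(x)$, they are connected in $D\cap\overline B_{2|x-y|}(x)$.} Suppose they are connected in $D\cap\overline B_\rho(x)$, with $|x-y|\le\rho\le r_0$. If $r_0$ is small, \eqref{nR} gives a generic $z\in B_{\rho/10}(x)$ with $n_{2\rho}(z)=0$. Then $x,y$ are connected in $D\cap\overline B_{|x-y|+\rho/10}(z)$, hence in $D\cap\overline B_{|x-y|+\rho/5}(x)$. Iterate.

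\emph{Step 2: proof of (1).} Let $R=d^{1-\theta}$, with $\theta>0$ small. Let $\cC'$ be the component of $D\cap\overline B_{4R}(x)$ containing $x$; it contains $y$ by Step 1. Put $z_0=\frac{x+y}2$ and $h=\dist(z_0,\cC')\le d/2$. Suppose that $h\ge2d^2/R$.

Let $\Pi'\subset\partial D$ be the set of nearest points in $\cC'$ of points of $B_{h/3}(z_0)$. For $p\in\Pi'$ and $R/2\le r\le R$, the point $z=p+r\nu_p$ satisfies $|z-z_0|\le r-h/3$. Hence
\[
\min\{|x-z|^2,|y-z|^2\}\le(r-h/3)^2+d^2/4<r^2 .
\]
So the component of $D\cap B_{6R}(z)$ containing $\cC'$ has a birth at distance less than $r$. Either $(p,r)$ is bad or it is a second birth, and in both cases $n_{6R}(z)\ge1$. Therefore almost every $z$ has at most $3n_{6R}(z)$ feet in $\Pi'\times[R/2,R]$. The Jacobian is a polynomial of degree at most $n$ in $r$, so
\[
|B_{h/3}|\le\int_{\Pi'}\int_0^R\prod_i|1+r\hk_i|\le C\int_{\Pi'}\int_{R/2}^R\prod_i|1+r\hk_i|\le CR^{n+1+\alpha}.
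\]
In all cases $h\le2d^{1+\theta}+CR^{1+\alpha/(n+1)}\le Cd^{1+\alpha'}$. Take for $y'$ a point of $\cC'$ nearest to $z_0$, and apply Step 1.

\emph{Step 3: proof of (2).} Put $y_0=y$ and $y_{i+1}=y_i'$. Then $y_i\to x$ geometrically, and the direction of $y_i-x$ changes by at most $C|y_i-x|^{\alpha'}$ at each step. The limiting direction has nonpositive inner product with $\nu_x$. Summing the changes gives (2).

\emph{Step 4: passage to $E_t$.} Halve $r_0$, and take $D$ at a level $t'>t$. For large $j$ it contains $\cC$, and locally it lies in $\{u\le t'+o(1)\}$. Let $j\to\infty$ and then $t'\downarrow t$. Hausdorff limits of connected compact sets are connected, so (1) follows. For (2), take $x''\notin E_t$ close to $x$ and $t'<u(x'')$. Apply Step 3 at the first point of $\partial D$ on the segment from $x$ to $x''$, and let $x''\to x$.
\end{proof}

\section{The curvature estimate}\label{s:curv}
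Call $t\in(0,t_1)$ \emph{generic} if it is not a local maximum value or a local minimum value of $u$. This excludes countably many $t$. For generic $t$, translate the graphs vertically by $-t/\e$. Then the regions above and below them converge, locally in the Hausdorff sense, to $E_t\times\bR$ and to the closure of its complement.

\begin{lemma}\label{visc}
Let $t$ be generic or zero. Let a smooth hypersurface with hyperbolic principal curvatures $\kappa'\in\bR^n$ touch $\partial E_t$ locally, with matching orientation. If it touches from outside $E_t$ and $\kappa'\in K_k$, then $f(\kappa',0)\le t$. If it touches from inside, then $\kappa'\in K_k$ and $S_k(\kappa')\ge c_0$.
\end{lemma}

\begin{proof}
Let $t$ be generic and let the hypersurface be $\{\Psi=0\}$, touching at $x_0$. In the first case, maximize $\Psi-\theta|x-x_0|^2-\theta(s-t/\e)^2$ locally over the region above $G$. The maximum points lie on $G$ and converge to $(x_0,0)$ after translation. At these points $\omega\to0$ and $B\ge(\kappa',0)-O(\theta)-o(1)$, while $f(B)\to t$. Let $j\to\infty$ and then $\theta\to0$. The second case is the same, using the region below $G$. For $t=0$, let generic $t\downarrow0$ and argue in the same way.
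\end{proof}

\begin{lemma}\label{split}
For every $\theta>0$ there is $r>0$ with the following property. For generic $t$ and $x_0\in\partial E_t\cap\cK$, there is a linear subspace $P\subset\bR^{n+1}$ of dimension $m+1$ such that the projection of $\nu_x$ to $P$ has length at most $\theta$ whenever $x\in\partial E_t$ lies in the same component of $E_t\cap\overline B_r(x_0)$ as $x_0$.
\end{lemma}

\begin{proof}
Suppose this fails for $r_i\to0$, at levels $t_i$ and points $x_i$. Let $\cC_i$ be the component of $E_{t_i}\cap\overline B_{r_0/4}(x_i)$ containing $x_i$, where $r_0$ is given by Proposition \ref{conv} for a neighborhood of $\cK$. A subsequence of $(\cC_i-x_i)/r_i$ converges to a closed set $\cC_\infty\ni0$. It is convex by Proposition \ref{conv}(1). Write $\cC_\infty=\bR^a\times\cC'$, with coordinates $(y'',y')$, where $\cC'$ contains no line.

We claim that $a\ge m+1$. Suppose $a\le m$. There is a unit vector $e$ with $\langle e,y'\rangle\ge c|y'|-C$ on $\cC'$, where $0<c\le1$. Consider
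\[
\Psi=-\langle e,y'\rangle+\gamma|y'|^2-\gamma'|y''|^2\quad\text{on}\quad\mathcal O=\{|y'|\le\rho,\ |y''|\le\rho'\},
\]
with $\rho$ large, $\gamma=c/(4\rho)$, $\gamma'\ll\gamma$, and then $\rho'$ large. We have $\Psi(0)=0$, $\Psi<0$ on $\cC_\infty\cap\partial\mathcal O$, and $|D\Psi|\ge\frac12$. On any hyperplane, $D^2\Psi$ has at least $n-a\ge k$ eigenvalues equal to $2\gamma$, and the others are at least $-2\gamma'$. So the curvatures of the level sets of $\Psi$ lie in a compact subset of $K_k$.

For large $i$, $\Psi$ is negative on the intersection of $\partial\mathcal O$ with the rescaled $\cC_i$. A component of a compact set is the intersection of its open and closed neighborhoods. So the same holds for some such neighborhood of $\cC_i$ in $E_{t_i}\cap\overline B_{r_0/4}(x_i)$. Hence $\Psi$ has a local maximum on the rescaled $E_{t_i}$ inside $\mathcal O$. At the original scale, the touching level set has $f(\kappa',0)\ge c/r_i$. This contradicts Lemma \ref{visc} and proves the claim.

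Take $P\subset\bR^a$ of dimension $m+1$. For $x\in\cC_i\cap\overline B_{r_i}(x_i)$ and a unit vector $e\in P$, the points $x\pm r_ie$ are within $o(r_i)$ of $\cC_i$. If $x\in\partial E_{t_i}$, Proposition \ref{conv}(2) gives $\langle e,\nu_x\rangle=o(1)$ uniformly. This is a contradiction.
\end{proof}

\begin{theorem}\label{ball}
For every compact $\cK\subset\cT$ there is $r_1>0$ such that, for almost every $t\in(0,t_1)$, each point of $\partial E_t\cap\cK$ lies on the boundary of a ball of radius $r_1$ contained in $E_t$.
\end{theorem}

\begin{proof}
Enlarge $\cK$ to contain a neighborhood of the original set in $\cT$, and let $\cK'$ be as in Lemma \ref{weight}. Let $t$ be generic, let $\gamma>0$ be arbitrary, and put $\theta_1=\theta_0/8$. The main point is that, with $C$ independent of $\gamma$ and $t$,
\begin{equation}\label{main}
\tm\le C(1+\gamma\phi)^l\quad\text{over }\cK\cap\{|u_j-t|\le\sqrt\e/2\},\qquad j\ge j(\gamma,t).
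\end{equation}

\emph{Step 1: local planes.} Let $\mathcal R_j$ be the set of points of the window over $\cK'$ at which $\gamma\phi\le4/\theta_1$. On $\mathcal R_j$ we have $\omega\to0$, and $\tm$ is bounded in terms of $\gamma$ by \eqref{first}. Let $E'$ be the compact set of limit points of the projections of the sets $\mathcal R_j$. As $t$ is generic, $E'\subset\partial E_t$. The inscribed balls converge, so each $x\in E'$ is touched by a ball in $E_t$ of radius $r'(\gamma)>0$. The normals of $G$ converge to its normal, which is $\nu_x$.

Let $\theta>0$ be small, to be chosen, and take $r$ from Lemma \ref{split} for $\cK'$. Let $x_0\in E'$. Because of the inscribed balls, only finitely many components of $E_t\cap\overline B_r(x_0)$ meet $E'\cap\overline B_{r/2}(x_0)$. Choose an open neighborhood $O$ of the one containing $x_0$, whose closure misses the others.

Cover $E'$ by finitely many sets $O_i\cap B_{r/8}(x_i)$ of this form, and let $P_i$ be the planes from Lemma \ref{split}. Let $V_0=\partial_s$, and let $V_1,\dots,V_{m+1}$ be $\varrho$ times a Euclidean orthonormal basis of $P_i$. Put $g_i=\sum_a\langle\nu,V_a\rangle^2$. For large $j$, the projection of $\mathcal R_j$ lies in $\bigcup_iO_i\cap B_{r/8}(x_i)$ and misses each $\partial O_i\cap\overline B_{r/2}(x_i)$. Moreover $g_i\le2\theta^2$ on the part of $\mathcal R_j$ over $O_i\cap\overline B_{r/2}(x_i)$.

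\emph{Step 2: a bounded supersolution.} On that part, the vectors $V_a^\top$ are almost orthonormal. By \eqref{LV} and Lemma \ref{alg}(4),
\[
Lg_i\ge c(\kappa^-)^2-4\theta^2Q-C(1+\sqrt Q).
\]
Define there $\psi_i=2-\Lambda_1g_i+16|x-x_i|^2/r^2$. Choose $\Lambda_1$ large, and then $\theta$ so small that $\Lambda_1\theta^2\le\theta_0/8$. Lemma \ref{alg}(3) shows that $\psi_i$ satisfies \eqref{psi} wherever $1\le\psi_i\le3$, with $C_1$ independent of $\gamma$, $t$ and $j$.

Let $\psi_*$ be the minimum of those $\psi_i$ which are defined at a given point of $\mathcal R_j$. Then $1\le\psi_*\le3$, and $\psi_i>5$ where $|x-x_i|=r/2$. So $\psi_*$ is continuous, and is touched from above at each point by some $\psi_i$. Now set
\[
\psi=\min\{\psi_*+\gamma\phi,\ 4+(1-\theta_1)\gamma\phi\}.
\]
The second function is the smaller one when $\gamma\phi\ge3/\theta_1$, so it extends $\psi$ to the whole window over $\cK'$. It can be the smaller one only if $\gamma\phi\ge1/\theta_1$, and there it satisfies \eqref{psi} by \eqref{super}. The first function is supported from above by a sum of two functions satisfying \eqref{psi}. Since $\cK'$ does not depend on $\Lambda$, Lemmas \ref{mp} and \ref{weight} give \eqref{main}.

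\emph{Step 3: points where $\phi$ is bounded.} For a compact set $\cK''$, the integral over $t$ of the volume of $\cK''\cap\{|u_j-t|\le\e\}$ is at most $C\e$. By Fatou's lemma, for almost every $t$ this volume is at most $C_t\e$ along a subsequence. Fix such a generic $t$, with $\cK''$ a neighborhood of $\cK$.

Let $x_0\in\partial E_t$ lie in the original compact set. Arbitrarily near $x_0$ there are two equal balls, one in $\{u<t\}$ and one in $\{u>t\}$. Consider the parallel segments joining them. On one of these, $u_j$ passes from $t-\e$ to $t+\e$ within a set of length at most $C'\e$, where $C'$ is independent of $j$. So this segment has a point with $|u_j-t|\le\e$ at which $\phi$ is bounded independently of $j$.

Choose $\gamma$ so small that $\gamma\phi\le1$ at these points. By \eqref{main}, their limit is a point of $\partial E_t$ touched by an inscribed ball of a fixed radius $r_1$. Such points accumulate at $x_0$, so $x_0$ has the same property.
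\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $E=E_0=\bigcap_{t>0}E_t$. Every point of $\partial E$ is a limit of points of $\partial E_t$ as $t\downarrow0$. By Theorem \ref{ball}, it is touched by an inscribed ball of locally uniform radius.

Let $x\in\partial E$. Any point of $E$ near $x$ is joined by a segment in $E$ to a nearest boundary point, and hence to such a ball. So only finitely many components of $E\cap\overline B_{r_0/4}(x)$ come near $x$. They are closed, so near $x$ there is only one.

By Proposition \ref{conv}(2), each boundary point near $x$ is therefore touched from outside by a uniform $C^{1,\alpha'}$ hypersurface, and from inside by a uniform ball. It follows that $E$ is a $C^1$ domain, and that $\partial E$ is locally the graph of a semiconvex function. By Lemma \ref{visc}, its mean curvature is nonnegative in the viscosity sense, so the graph is $C^{1,1}$.

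Lemma \ref{visc} also shows that $\partial E$ is a viscosity solution of $S_k=c_0$. Its curvatures lie almost everywhere in a locally compact range, namely a bounded part of $K_k\cap\{S_k=c_0\}$, where the equation is concave and uniformly elliptic. By the Evans--Krylov theory \cite{CC} and Schauder estimates, $\Sigma=\partial E$ is smooth.

The hypersurface $\Sigma$ is properly embedded, hence complete. Finally, $E$ contains $K$ and misses the sets $\{d_U\ge d_1+1\}$ with $U\subset\Omega$. So $E$ and its complement have the required ideal boundaries, and $\partial_\infty\Sigma=\Gamma$.
\end{proof}

\section{The counterexample}\label{s:ex}
Now $m=n-k\ge6$, and we reuse letters freely. Put $p=k+3$ and $q=m-4\ge2$. Write points of $\bR^{n+1}$ as $(X,Y)\in\bR^{p+1}\times\bR^{q+1}$, with
\[
x=|X|=r\sin\alpha,\qquad y=|Y|=r\cos\alpha .
\]
All regions below are invariant under $O(p+1)\times O(q+1)$. We denote by $\tk$ the Euclidean principal curvatures of a boundary and by $h=\langle(X,Y),\nu\rangle$ its support function.

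\begin{lemma}\label{leaves}
There are $\alpha_0\in(0,\pi/2)$ and closed regions $I\subset\{\alpha<\alpha_0\}$ and $O\supset\{\alpha\le\alpha_0\}$, with $C^1$ and piecewise smooth boundaries, such that:
\begin{enumerate}
\item on $\partial O$, $h>0$, $\tk\in\overline{K_k}$ and $S_{k-1}(\tk)>0$;
\item on $\partial I$, $h<0$ and $\tk\notin K_k$;
\item along both boundaries, $\alpha\to\alpha_0$ and $-\dfrac{r\,d\alpha/dr}{\alpha-\alpha_0}\to\dfrac{4m}{2m-5}<\dfrac72$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a region $\{x\le x(y)\}$ with $x'>0$. Its curvatures are $a>0$ with multiplicity $p$, $-ta$ with multiplicity $q$, and $\hat\chi ta$, where
\[
t=\frac{xx'}y,\qquad \hat\chi=-\frac{yx''}{x'(1+x'^2)} .
\]
Put $w=yx'/x$. Then $\tan^2\alpha=t/w$, and $h$ has the sign of $1-w$. Also
\begin{equation}\label{sys}
\frac{d\log t}{d\log y}=w-1-\hat\chi(1+wt),\qquad \frac{d\log w}{d\log y}=1-w-\hat\chi(1+wt).
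\end{equation}

Let $e_j(t)$ be the coefficient of $z^j$ in $g=(1+z)^p(1-tz)^q$. Let $[0,t_*)$ be the interval on which $(1,\dots,1,-t,\dots,-t)\in K_{k-1}$, and put $\chi(t)=-e_k/(te_{k-1})$ there. For $t<t_*$, we have $\tk\in K_k$ if and only if $\hat\chi>\chi(t)$.

The function $t\chi$ increases from a negative value to $+\infty$; indeed $e_k(t_*)\neq0$, because $g$ has only real nonzero roots. Let $t_0$ be its zero, and define $t_+>t_0$ by $t\chi=1$. Let $t_-$ be the largest $t<t_0$ with $\chi=-1$. Put $\tan^2\alpha_0=t_0$. For $q=2$, $e_k$ is a positive multiple of $20-10kt+k(k-1)t^2$, which is negative at $t=3/k$. Increasing $q$ decreases $t_0$, so always $t_0<3/k$.

Compare coefficients of $z^k$ in $(1+z)(zg_z-tg_t)=pzg$ and $(1-tz)g_t=-qzg$. This gives $(1+t)te_{k-1}'=ke_k+(qt-4)e_{k-1}$ and $e_k'=te_{k-1}'-qe_{k-1}$. Hence
\begin{equation}\label{ric}
\Delta:=(1+t)t\chi'=m(1-t\chi)+3\chi+(k+3)t\chi+kt\chi^2 .
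\end{equation}
On $[t_-,t_+]$ we have $t\chi\le1$, so we get a lower bound for $\Delta$ by replacing $m$ with $6$.

On this interval put $v=-\chi$, $\Lambda=\frac25(1+\max\{v,0\})$ and $\zeta=\Lambda v$, and define
\[
W(t)=\frac{1-\zeta}{1+\zeta t}>0,\qquad
\mathfrak s=\frac{d\log W}{d\log t}=\frac{\zeta_v\Delta-\zeta t(1-\zeta)}{(1-\zeta)(1+\zeta t)} .
\]
We claim that $\mathfrak s>\frac{1+\Lambda}{1-\Lambda}$, which is equivalent to
\begin{equation}\label{key}
(1-\Lambda)\zeta_v\Delta>(1-\zeta)(1+\Lambda+2\zeta t).
\end{equation}
For $t\ge t_0$ this reads $6\Delta>(5+2\chi)(7-4t\chi)$. It holds because $\Delta\ge6+3\chi-t\chi$.

For $t\le t_0$ we have $0\le v\le1$ and $kt\le3$, so $\Delta\ge6-6v+3v^2+3tv$. It suffices to show that
\[
(3-2v)(2+4v)(6-6v+3v^2+3tv)-(5-2v-2v^2)\big(7+2v+4tv(1+v)\big)>0
\]
for $0\le t\le3/2$. The left side is affine in $t$. At $t=0$ it equals
\[
1+8v(2-v)(1-2v)^2+4v^2(1-v)(3-2v)>0 .
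\]
At $t=3/2$ it equals $1+13v-42v^2+64v^3-12v^4\ge1+v(13-42v+52v^2)>0$. This proves \eqref{key}.

Now solve $d\log t/d\log y=2(1-W)/(\mathfrak s-1)$ for $y\ge1$, starting from $t=t_-$ or from $t=t_+$, and put $x=y\sqrt{t/W(t)}$. These two curves have $w=W(t)$, and $t\to t_0$ along them. Since $\mathfrak s(t_0)=2m/5$, linearizing at $t_0$ gives (3). Using $1-w=\zeta(1+wt)$ in \eqref{sys}, we find
\[
-\hat\chi=\zeta\,\frac{\mathfrak s+1}{\mathfrak s-1}.
\]
By \eqref{key}, $\hat\chi$ lies strictly between $0$ and $\chi$. So $\hat\chi>\chi$ and $w<1$ on the first curve, while $\hat\chi<\chi$ and $w>1$ on the second.

For $y\le1$, continue each curve in a $C^1$ way by the hyperbola $x^2=t_\mp y^2+\mathrm{const}$, up to the axis. This generates a smooth quadric cap. On it $t$ is constant and $\hat\chi=(w-1)/(1+wt)\in[-1,1/t]$. Thus $\hat\chi\ge\chi(t_-)$ on the first cap and $\hat\chi\le\chi(t_+)$ on the second, and $1-w$ keeps its sign. The first curve bounds $O$ and the second bounds $I$. Finally, on $\partial O$ all $S_{k-1}(\tk|i)$ are nonnegative and one of them is a positive multiple of $e_{k-1}$. So $S_{k-1}(\tk)>0$.
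\end{proof}

We pass to the ball model, in which
\begin{equation}\label{ballmodel}
\kappa=\tfrac12(1-r^2)\tk+h .
\end{equation}
Let $\rho$ be the hyperbolic distance from the origin. For a region $\{\alpha\le\alpha(\rho)\}$, let $\varsigma$ be the radial component of the unit normal. The principal curvatures are $\varsigma'+\varsigma\coth\rho$ and the vector $\kappa'$ with $p$ entries $\kappa_X$ and $q$ entries $\kappa_Y$, where
\[
\kappa_X=\varsigma\coth\rho+\frac{\sqrt{1-\varsigma^2}\cot\alpha}{\sinh\rho},\qquad
\kappa_Y=\varsigma\coth\rho-\frac{\sqrt{1-\varsigma^2}\tan\alpha}{\sinh\rho}.
\]
So the equation in \eqref{P} becomes
\begin{equation}\label{ode}
\alpha'=-\frac{\varsigma}{\sqrt{1-\varsigma^2}\,\sinh\rho},\qquad \varsigma'=-\varsigma\coth\rho-f(\kappa'),\qquad \kappa'\in K_{k-1},
\end{equation}
with $f=(S_k-c_0)/S_{k-1}$ now a function of $n-1$ variables.

\begin{lemma}\label{odelem}
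There are $R,K>0$ such that the following holds for small $\sigma$. For $0<s\le s_0=1/(2K)$, let $\alpha_s^+$ and $\alpha_s^-$ solve \eqref{ode} with the Cauchy data of $s\partial O$ and $s\partial I$ at $r=Ks$. These solutions exist up to $\rho=\infty$, and $|\alpha_s^\pm-\alpha_0|\le\alpha_0/2$ for $\rho\le R$. There is also a solution $\alpha_*$ on $(0,\infty)$, with a limit at infinity, such that
\[
\pm(\alpha_s^\pm-\alpha_*)\ge c(s)>0,\qquad \sup|\alpha_*-\alpha_0|\to0\ \text{ as }\sigma\to0 .
\]
Here $c(s)$ is independent of $\sigma$ and locally bounded below in $s$.
\end{lemma}

\begin{proof}
Fix $R$ large, and put $w_1=\alpha-\alpha_0$ and $w_2=\frac72w_1-\varsigma$.

\emph{The range $\rho\le R$.} Multiplied by $\sinh\rho$, the right sides of \eqref{ode} are smooth up to $\rho=0$. For $c_0=0$, the point $(\alpha_0,0)$ is stationary. By \eqref{ric}, the derivatives of $S_k/S_{k-1}$ with respect to $\kappa_X$ and $\kappa_Y$ there are $m\sin^2\alpha_0$ and $m\cos^2\alpha_0$. Hence the linearized system is
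\[
\sinh\rho\;w_1'=-\tfrac72w_1+w_2,\qquad \sinh\rho\;w_2'=(\tfrac72\Theta-2m)w_1-\Theta w_2,
\]
where $\Theta=(m+1)\cosh\rho-\frac72$. Since $m\ge6$, we have $\frac72\Theta-2m\ge\frac32m-\frac{35}4>0$.

For some $\gamma<7/2$, this linear field points strictly into the rectangles $\{|w_1|\le\theta,\ |w_2|\le\gamma\theta\}$. The same is true for \eqref{ode} when $\theta$ is small and $\theta\ge Cc_0$. Fix such a small $\theta\le\alpha_0/2$. The difference of two solutions in this rectangle solves a linear system with positive off-diagonal coefficients. So if its components $w_1,w_2$ are both positive, they remain so, and $w_1$ has a lower bound by Gronwall's inequality.

Let $\alpha_*$ be a limit of solutions starting from $(\alpha_0,0)$ at radii tending to $0$. It has $w_1,w_2=O(c_0)$ on every bounded interval. By Lemma \ref{leaves}(3), for large $K$ the data of $\alpha_s^\pm$ lie in the rectangle and have $\pm w_1,\pm w_2>0$. These data do not depend on $s$ or $\sigma$. This settles the range $\rho\le R$.

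\emph{The range $\rho\ge R$.} While $|\varsigma|\le\frac12$ we have $|\alpha'|\le1/\sinh\rho$, so $\alpha$ stays close to $\alpha_0$. The $\varsigma$-derivatives of $\kappa_X,\kappa_Y$ are then at least $\frac12$, and their $\alpha$-derivatives are $O(1/\sinh\rho)$.

The condition $S_1(\kappa')>0$ keeps $\varsigma>-\frac12$. At $\varsigma=\frac12$ we have $f(\kappa')>0$, so $\varsigma'<0$. Near $\partial K_{k-1}$, $f(\kappa')$ is very negative. There $\varsigma'$ is large and both $\kappa_X$ and $\kappa_Y$ increase. So the solutions exist for all $\rho\geq R$, and $\alpha$ converges, uniformly in $\sigma$. This also gives $\sup|\alpha_*-\alpha_0|\to0$.

Let $(\bar\alpha,\bar\varsigma)$ be the difference of two solutions. If $\bar\varsigma=\frac72\bar\alpha>0$, then the differences of $\kappa_X$ and $\kappa_Y$ are positive. As $f$ is increasing, $\bar\varsigma'\le-\bar\varsigma$, while $|\bar\alpha'|\le2\bar\varsigma/\sinh\rho$. Hence the inequality $\bar\varsigma<\frac72\bar\alpha$ persists while $\bar\alpha>0$. It implies $\bar\alpha'\ge-7\bar\alpha/\sinh\rho$. Therefore $\bar\alpha\ge c\,\bar\alpha(R)$ for all $\rho\ge R$.
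\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\alpha_\infty=\lim_{\rho\to\infty}\alpha_*$ and $\Omega=\{\alpha>\alpha_\infty\}\subset\bS^n$. Send a point of $\bS^n\cap\{X=0\}$ to infinity. Then $\Omega$ becomes a bounded domain in $\bR^n$, with real analytic boundary diffeomorphic to $\bS^p\times\bS^q$. Suppose that $\partial E$ is a solution.

For $0<s\le s_0$, let $O_s$ be the region which equals $sO$ for $r\le Ks$ and $\{\alpha\le\alpha_s^+\}$ for $r\ge Ks$. Define $I_s$ in the same way from $sI$ and $\alpha_s^-$. By Lemma \ref{odelem} and Lemma \ref{leaves}(3), we can fix $s_1\in(0,s_0)$ such that for all small $\sigma$, within the unit ball,
\[
s_1O\subset O_{s_0},\qquad I_{s_0}\subset s_1I,
\]
and $s_1\partial O$ and $s_1\partial I$ meet $\bS^n$ at angles greater and less than $\alpha_\infty$, respectively.

By \eqref{ballmodel} and Lemma \ref{leaves}, $\kappa\notin K_k$ on every $s\partial I$. On $s\partial O$ we have $\kappa\in K_k$ and
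\[
S_k(\kappa)\ge\binom nkh^k,\qquad S_k(\kappa)\ge h\,S_{k-1}\big(\tfrac12(1-r^2)\tk\big).
\]
For $s\ge s_1$, $h$ has a positive lower bound in the unit ball. For $s\le s_0$ and $r\le Ks$, the second inequality gives $S_k(\kappa)\ge cs^{2-k}\ge c$. So for small $\sigma$ we have $S_k(\kappa)>c_0$ on all these pieces. At the junctions, these statements hold for the curvatures on either side, which suffices for comparison.

For large $s$, the region $sO$ contains the unit ball and $sI$ misses it. Decrease $s$ to $s_1$. The barriers stay away from $\partial\Omega$ at infinity, and a first interior contact with $\partial E$ contradicts the curvature inequalities. Hence $I_{s_0}\subset E\subset O_{s_0}$.

Now decrease $s$ from $s_0$ in the families $I_s$ and $O_s$. By Lemma \ref{odelem}, there is again no contact at infinity. A first contact in $\{r\le Ks\}$ is impossible as before. In $\{r>Ks\}$ the barrier is an admissible solution of the same equation. There the strong maximum principle would spread a contact up to $r=Ks$, which is impossible. Therefore $I_s\subset E\subset O_s$ for all $s\in(0,s_0]$.

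Letting $s\to0$, we find that $0\in\partial E$ and that $\alpha\ge\alpha_0/2$ on $\partial E$ near the origin. But the tangent hyperplane of $\partial E$ at the origin contains a nonzero vector with $X=0$, since $q+1\ge2$. This is a contradiction.
\end{proof}

\end{document}
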